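\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corol}[thm]{Corollary}
\newtheorem*{thmA}{Theorem}

\def\R{\mathbb{R}}
\def\Hy{\mathbb{H}}
\def\eps{\varepsilon}
\def\bG{\overline{\Gamma}}

\DeclareMathOperator\dist{dist}
\DeclareMathOperator\vol{vol}
\DeclareMathOperator\Fix{Fix}
\DeclareMathOperator\Min{Min}
\DeclareMathOperator\Isom{Isom}
\DeclareMathOperator\End{End}
\DeclareMathOperator\tr{tr}
\DeclareMathOperator\mass{mass}

\begin{document}

\begin{abstract}
Let $\Gamma$ be a discrete cocompact group of isometries of the hyperbolic space $\Hy^n$, possibly with torsion. Gromov asked whether every compact manifold has the form $\Hy^n/\Gamma$. We show that the answer is negative. If $n$ is large and even then $\Hy^n/\Gamma$ is never homeomorphic to a sphere, and for every large $n$ it is never homeomorphic to a ball. The second statement extends Vinberg's theorem on the absence of compact Coxeter polytopes in large dimensions. The group $\Gamma$ is not assumed to be arithmetic.
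\end{abstract}

\title[Manifolds which are not hyperbolic quotients]{On manifolds which are not quotients of hyperbolic space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}

Let $\Gamma$ be a cocompact lattice in $\Isom(\Hy^n)$. The topological space $\Hy^n/\Gamma$ can be a manifold even when $\Gamma$ has torsion, and this manifold need not be aspherical. Gromov \cite{Gr} asked whether every compact smooth manifold is PL-homeomorphic to such a quotient (we follow the formulation in Section 2 of \cite{PP}). This is true for surfaces, and Hilden, Lozano, Montesinos and Whitten \cite{HLMW} proved it for closed orientable $3$-manifolds. If $\Gamma$ is generated by reflections then the quotient is a ball, and the quotient by the orientation preserving subgroup is a sphere. Such groups are known for $n\le 8$, the examples of largest dimension being due to Bugaenko \cite{Bu}.

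In large dimensions there is evidence in the other direction. Vinberg \cite{Vi} showed that cocompact reflection groups do not exist for $n\ge 30$, and a recent preprint of Kolpakov \cite{Ko} lowers this to $n\ge 18$. These proofs use the combinatorics of convex polytopes. Panov and Petrunin \cite{PP} observed that a lattice whose quotient is a PL sphere is generated by rotations about subspaces of codimension two, and suggested, by analogy with Vinberg's theorem, that there are no such lattices when $n$ is large. As far as we know, Gromov's question has remained open. Our main result is:

\begin{thm}\label{thm main}
There are constants $n_0$ and $c_0>0$ with the following property. Let $n\ge n_0$ and let $\Gamma$ be a discrete subgroup of $\Isom(\Hy^n)$ such that $X:=\Hy^n/\Gamma$ is a compact topological manifold, possibly with boundary.
\begin{itemize}
\item[(a)] If $n$ is even and $\partial X=\emptyset$ then either $\Gamma$ is torsion free or $$(-1)^{n/2}\chi(X)\ge e^{c_0n}.$$
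\item[(b)] If $n$ is odd and $\partial X\ne\emptyset$ then either $\partial X$ carries a hyperbolic metric or $$(-1)^{(n-1)/2}\chi(X)\ge e^{c_0n}.$$
\end{itemize}
\end{thm}

Here $\chi(X)$ is the ordinary Euler characteristic of the space $X$, not the orbifold one. Theorem \ref{thm main} answers Gromov's question, even if arbitrary homeomorphisms are allowed:

\begin{corol}\label{cor main}
Let $n$ be large enough and let $\Gamma$ be a discrete subgroup of $\Isom(\Hy^n)$. Then $\Hy^n/\Gamma$ is not homeomorphic to a closed ball. If $n$ is even then it is not homeomorphic to a sphere, to a torus, or to a real or complex projective space.
\end{corol}

A \emph{flat} of $\Gamma$ is the fixed set of a finite subgroup of $\Gamma$. In particular, $\Hy^n$ is a flat. Let $\sigma_k$ be the volume of the unit $k$-sphere, so $\sigma_0=2$. If $F$ is a $k$-dimensional flat with setwise stabilizer $\Gamma_F$, put
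$$\mass(F):=\frac{2\vol(F/\Gamma_F)}{\sigma_k},$$
where the volume is $k$-dimensional and a point has volume $1$. Theorem \ref{thm main} rests on the following estimate.

\begin{prop}\label{prop mass}
For every $r\ge 1$ there are $n_1$ and $c_1>0$ with the following property. Let $n\ge n_1$ and let $\Gamma$ be a cocompact lattice in $\Isom(\Hy^n)$. Assume that the stabilizer of every point is generated by elements whose fixed sets have codimension at most $r$. Let $m\in\{n-1,n\}$, and let $M_k$ be the sum of the masses, over $\Gamma$-orbits, of the $k$-dimensional flats which lie in some $m$-dimensional flat. Then
$$\sum_{0\le k<m,\ k\ne 1}M_k\le e^{-c_1n}M_m.$$
\end{prop}

The plan of the proof has a parallel in Meiri's work \cite{Me} on reflective quotients. Following Conway and Thompson (see \cite{MH}), he uses Siegel's formula for the average number of roots to show that the forms with roots carry a small part of the mass of a genus of large rank. A lower bound for that small part then forces the remaining mass to be large. We do the same with the orbifold $\Hy^n/\Gamma$ in place of the genus and with flats in place of roots. There is no Siegel formula for a non-arithmetic lattice, and most of our work goes into bounding the average by using discreteness alone.

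\medskip
\noindent{\bf Remark.} The constant $n_0$ is effective but enormous, so for reflection groups the bounds of \cite{Vi,Ko} are much better than ours.

\medskip
\noindent{\bf Remark.} The Euler characteristic gives no information about closed manifolds of odd dimension, and we do not know whether spheres of large odd dimension are quotients of $\Hy^n$. We also do not decide the related question of \cite{PP}, whether a lattice of large dimension can be generated by elements of finite order.

\section{Proof of Theorem \ref{thm main}}\label{sec proof}

\noindent{\bf Preliminaries.} Let $\Gamma$ be a cocompact lattice in $\Isom(\Hy^n)$. A subspace of $\Hy^n$ means a non-empty complete totally geodesic submanifold. The flats form a $\Gamma$-invariant locally finite family of subspaces. Hence there are finitely many orbits of flats, and $\Gamma_F$ acts cocompactly on $F$. Let $G_F$ be the pointwise stabilizer of a flat $F$. It is the stabilizer of a generic point of $F$, and $F=\Fix(G_F)$. The group $\bG_F:=\Gamma_F/G_F$ is a cocompact lattice in $\Isom(F)$. If $g\in\bG_F$ has finite order then its fixed set in $F$ is a flat of $\Gamma$, namely the fixed set of the preimage of $\langle g\rangle$ in $\Gamma_F$.

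Let $\chi(\bG_F)$ be the orbifold Euler characteristic of $F/\bG_F$ and let $k=\dim F$. Passing to a torsion free subgroup of finite index and using the Gauss--Bonnet theorem, we get
\begin{equation}\label{eq GB}
\chi(\bG_F)=\begin{cases}(-1)^{k/2}\mass(F)& k \text{ even},\\ 0& k\text{ odd}.\end{cases}
\end{equation}

The assumption that the quotient is a manifold is used through the following result. A rotation is an orthogonal map whose fixed space has codimension two.

\begin{thmA}[Lange, Theorem A of \cite{La}]
Let $G$ be a finite subgroup of $\mathrm{O}(n)$ such that $\R^n/G$ is a topological manifold, possibly with boundary. Then $G$ is the product of a group generated by reflections and rotations and of groups conjugate to the binary icosahedral subgroup of $\mathrm{SO}(4)\subseteq\mathrm{SO}(n)$. The quotient $\R^n/G$ is homeomorphic to a closed half-space if $G$ contains a reflection, and to $\R^n$ otherwise.
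\end{thmA}

In the half-space case the image of the origin is a boundary point, since the boundary is closed and invariant under dilations. Thus, if $X=\Hy^n/\Gamma$ is a manifold then for every $x\in\Hy^n$:
\begin{itemize}
\item[(i)] The stabilizer $\Gamma_x$ is generated by elements whose fixed sets have codimension at most $4$.
\item[(ii)] $\Gamma_x$ contains an orientation reversing element if and only if it contains a reflection, and this happens if and only if $x$ lies over $\partial X$.
\end{itemize}

\medskip
\noindent{\bf Step A:} We express $\chi(X)$ in terms of masses. For a flat $F$ let $a(F)$ be the number of $g\in\Gamma$ with $\Fix(g)=F$. Note that $0\le a(F)\le |G_F|$. The next lemma is a form of a well known formula, see \cite{Br}.

\begin{lemma}\label{lem euler}
$\displaystyle \chi(\Hy^n/\Gamma)=\sum_{F \bmod \Gamma}\frac{a(F)}{|G_F|}\,\chi(\bG_F)$.
\end{lemma}

\begin{proof}
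Choose a $\Gamma$-invariant triangulation of $\Hy^n$ in which the stabilizer $\Gamma_\alpha$ of each simplex $\alpha$ fixes it pointwise. The flats are subcomplexes and $|\Gamma_\alpha|=\sum_{F\supseteq\alpha}a(F)$. Grouping the orbits of pairs $\alpha\subseteq F$ in two ways gives
\begin{align*}
\chi(\Hy^n/\Gamma)&=\sum_{\alpha\bmod\Gamma}\frac{(-1)^{\dim\alpha}}{|\Gamma_\alpha|}\sum_{F\supseteq\alpha}a(F)\\
&=\sum_{F\bmod\Gamma}a(F)\sum_{\alpha\subseteq F\bmod\Gamma_F}\frac{(-1)^{\dim\alpha}}{|\Gamma_\alpha\cap\Gamma_F|}.
\end{align*}
The last inner sum equals $\chi(\bG_F)/|G_F|$.
\end{proof}

\medskip
\noindent{\bf Step B:} Let $m$ be the even one of the numbers $n-1$ and $n$, let $M_k$ be as in Proposition \ref{prop mass}, and put $M':=M_0+M_2+\cdots+M_{m-2}$.

\begin{lemma}\label{lem half}
If $M'\ne 0$ then $M'\ge\frac12$.
\end{lemma}

\begin{proof}
Let $F$ have minimal dimension among the flats which contribute to $M'$. If $F$ is a point then its mass is $1$. Otherwise, let $\Lambda$ be the orientation preserving subgroup of $\bG_F$. The fixed set of a non-trivial torsion element of $\Lambda$ would be a flat of positive even codimension in $F$. Hence $\Lambda$ is torsion free and $\chi(F/\Lambda)$ is a non-zero integer. Equation (\ref{eq GB}) gives $\mass(F)\ge\frac12$.
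\end{proof}

\medskip
\noindent{\bf Step C:} Let $X$ be as in part (a) or part (b) of Theorem \ref{thm main}. Every even dimensional flat $F$ with $a(F)\neq 0$ lies in an $m$-dimensional flat. This is trivial in case (a). In case (b), an element with fixed set $F$ reverses orientation, so $G_F$ contains a reflection by (ii). For an $m$-dimensional flat, $a(F)/|G_F|$ equals $1$ in case (a) and $\frac12$ in case (b). By (i), Proposition \ref{prop mass} applies with $r=4$. Together with Lemma \ref{lem euler} and Equation (\ref{eq GB}) it gives
$$(-1)^{m/2}\chi(X)\ge\tfrac12M_m-M'\ge\left(\tfrac12e^{c_1n}-1\right)M'.$$
If $M'\ne0$ then, by Lemma \ref{lem half}, the right hand side is at least $e^{c_1n/2}$ for large $n$. We take $c_0=c_1/2$.

Assume now that $M'=0$. In case (a) all torsion elements preserve orientation by (ii), so their fixed sets have even dimension. Hence $\Gamma$ is torsion free.

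In case (b), every orientation reversing torsion element must be a reflection. If $x$ lies over $\partial X$ then $\Gamma_x$ is generated by its orientation reversing elements, so it is a finite reflection group. Its rank is at most $2$, because a product of three reflections with independent roots reverses orientation and is not a reflection. Thus, near a boundary point, $X$ is isometric to an open subset of a half-space or of a dihedral wedge. The boundary of either of these, with its path metric, is isometric to $\Hy^{n-1}$. Hence $\partial X$ is hyperbolic. This proves Theorem \ref{thm main}. \qed

\begin{proof}[Proof of Corollary \ref{cor main}]
The closed manifolds in the statement are not hyperbolic and satisfy $|\chi|\le n/2+1$, so part (a) excludes them. Part (b) excludes the ball when $n$ is odd. Suppose that $n$ is even and that $X=\Hy^n/\Gamma$ is a ball, and let $\Gamma^+$ be the orientation preserving subgroup. By (ii), the map $\Hy^n/\Gamma^+\to X$ is one-to-one over $\partial X$ and is a double covering, necessarily trivial, over the interior. Thus $\Hy^n/\Gamma^+$ is the double of $X$. This is a sphere, which is impossible.
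\end{proof}

\section{Proof of Proposition \ref{prop mass}}\label{sec prop}

Several known results compare the singular set of a quotient with its volume. Miyamoto \cite{Mi} bounded the volume of a totally geodesic boundary in terms of the volume of the manifold. Samet \cite{Sa} bounded the number of conjugacy classes of maximal finite subgroups linearly in the covolume, with a constant which depends on the dimension. We need to treat all codimensions together, and to keep track of the dependence on $n$.

The idea is as follows. Let $E$ be a flat of bounded codimension in a $k$-dimensional flat $F$. The volume of a tube of fixed radius around $E$ in $F$ exceeds the volume of $E$ by a factor which is exponential in $k$. We will show that these tubes can be chosen so that they overlap with a multiplicity which is only polynomial in $n$. Rotations of large order and short closed geodesics cause unbounded overlaps, and they have to be treated separately.

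Throughout this section $r$ is fixed and $n\ge 2$. The letters $C$ and $c$ denote positive constants which depend only on $r$ and may change from line to line.

\medskip
\noindent{\bf Preliminaries.} Let $V=\R^{n,1}$ with bilinear form $(\cdot,\cdot)$, and realize $\Hy^n$ as a sheet of $\{x\in V\mid (x,x)=-1\}$. Each $x\in\Hy^n$ defines a Euclidean norm on $V$ by $|v|_x^2:=(v,v)+2(v,x)^2$. Let $\|\cdot\|_x$ be the corresponding operator norm. Since a transvection of length $R$ has eigenvalues $e^{\pm R}$ and $1$, for every $Z\in\End(V)$ and every isometry $g$ we have
\begin{equation}\label{eq norms}
\|Z\|_y\le e^{2\dist(x,y)}\|Z\|_x,\qquad \|g\|_x=\|g^{-1}\|_x=e^{\dist(x,gx)}.
\end{equation}
We say that $g$ is \emph{small at $x$} if $\|g-1\|_x\le\frac1{10}$. The \emph{support} of $g$ is $(g-1)V$, and the \emph{rank} of $g$ is the dimension of its support. The rank of a product is at most the sum of the ranks. The rank of an elliptic element is the codimension of its fixed set.

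A cocompact lattice has no parabolic elements. Thus each of its elementary subgroups is finite or preserves a geodesic, and each of its elements $g$ is semisimple. Let $\Min(g)$ be the fixed set of $g$ if $g$ is elliptic and its axis if $g$ is loxodromic. For $y\in\Min(g)$ the operator $g$ is normal with respect to $|\cdot|_y$. Hence $\|g-1\|_y$ is the spectral radius of $g-1$, and so it is at most $\|g-1\|_x$ for every $x$.

We will repeatedly use three elementary facts.

\smallskip
\noindent\emph{Packing.} A set is $\delta$-separated if distinct points of it are at distance at least $\delta$. A $\delta$-separated subset of a ball of radius $R$ in a $d$-dimensional normed space has at most $(1+2R/\delta)^d$ points.

\smallskip
\noindent\emph{Unfolding.} Let a group $\Delta$ act on $\Hy^k$ properly discontinuously by isometries, with finite kernel $K$. Let $(\Omega_i)_{i\in I}$ be an equivariant family of Borel sets indexed by a countable $\Delta$-set, and let $\Delta_i$ be the stabilizer of $i$. Then
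\begin{equation}\label{eq unfold}
\int_{\Hy^k/\Delta}\#\{i\in I\mid x\in\Omega_i\}\,dx=\sum_{i\bmod\Delta}[K:K\cap\Delta_i]\vol(\Omega_i/\Delta_i).
\end{equation}
This identity takes the place of Siegel's formula.

\smallskip
\noindent\emph{Expansion.} Let $E$ be a subspace of codimension $d\ge1$ in $\Hy^k$ and let $D\ge0$. Let $\Phi_{E,D}:\Hy^k\setminus E\to\Hy^k$ move each point a distance $D$ away from $E$ along the perpendicular. This map is injective and commutes with the isometries which preserve $E$. In normal coordinates around $E$ the volume density at distance $u$ is $\sinh^{d-1}u\,\cosh^{k-d}u$. Hence the Jacobian of $\Phi_{E,D}$ is at least $(\cosh D)^{k-1}$ everywhere.

\medskip
\noindent{\bf Step A:} We count the elements of bounded rank which almost fix a given point. The first lemma is the classical argument of Zassenhaus and Frobenius (see Chapter 8 of \cite{Ra}). We include it because the constant must not depend on $n$.

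\begin{lemma}\label{lem commute}
Let $\Gamma$ be a cocompact lattice in $\Isom(\Hy^n)$ and let $x\in\Hy^n$.
\begin{itemize}
\item[(a)] The elements of $\Gamma$ which are small at $x$ commute.
\item[(b)] There is an orthogonal direct sum decomposition $V=V_1\oplus\cdots\oplus V_l$ such that the support of each of these elements is a sum of some of the $V_i$.
\item[(c)] For $q\ge1$ there are at most $(n+3)^q$ subspaces $\Min(g)$ with $g\in\Gamma$ small at $x$ and of rank at most $q$.
\end{itemize}
\end{lemma}

\begin{proof}
Write $[a,b]=aba^{-1}b^{-1}$. If $a$ and $b$ are small at $x$ then
\begin{equation}\label{eq comm}
\|[a,b]-1\|_x\le2\|a^{-1}\|_x\|b^{-1}\|_x\|a-1\|_x\|b-1\|_x\le\tfrac14\|b-1\|_x.
\end{equation}
By discreteness, all sufficiently long iterated commutators in $a$ and $b$ are trivial, so $\langle a,b\rangle$ is nilpotent. Therefore it fixes a point or preserves a geodesic. Let $W\subseteq V$ be the orthogonal complement of this point or geodesic; it is positive definite. The eigenvalues of $a$ and $b$ are within $\frac1{10}$ of $1$. Hence $a$ and $b$ do not reverse the geodesic, and so they commute on $W^\perp$. Their restrictions to $W$ are orthogonal maps within $\frac1{10}$ of the identity.

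We now work on $W$. Put $b_0=b$ and $b_{j+1}=[a,b_j]$. As in (\ref{eq comm}), $\|b_j-1\|\le\frac1{10}$ for all $j$, and we know that $b_j=1$ for large $j$. It is enough to show that $b_{j+2}=1$ implies $b_{j+1}=1$. If $b_{j+2}=1$ then $a$ commutes with $b_jab_j^{-1}$. If these two maps were different, they would have a common complex unit eigenvector $w$ with different eigenvalues. Then $w$ and $b_j^{-1}w$ would be orthogonal eigenvectors of $a$, which contradicts $\|b_j-1\|\le\frac1{10}$. This proves (a).

Since $g$ is semisimple, $V$ is the orthogonal direct sum of $(g-1)V$ and $\ker(g-1)$, and the projection onto $(g-1)V$ is a polynomial in $g$. By (a) these self-adjoint projections commute, and we let the $V_i$ be their joint eigenspaces. This proves (b).

There are at most $n+1$ spaces $V_i$, so there are at most $(n+2)^q$ possible supports of dimension at most $q$. The fixed set of an elliptic element is determined by its support, and commuting loxodromic elements have the same axis. This proves (c).
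\end{proof}

The next lemma combines the usual proof of the Margulis lemma with the polynomial method for sets with few distances \cite{DGS}. Note that packing alone would give a bound which is exponential in $n$.

\begin{lemma}\label{lem count}
There is $0<t\le\log2$, depending only on $r$, with the following property. Let $\Gamma$ be a cocompact lattice in $\Isom(\Hy^n)$, let $x\in\Hy^n$ and let $0<\delta\le1$. Let $S\subseteq\Gamma$ consist of elements of rank at most $r$ which move $x$ by at most $t$. If $S$ is $\delta$-separated with respect to $\|\cdot\|_x$ then $|S|\le(n/\delta)^C$.
\end{lemma}

\begin{proof}
Put $J:=481^{4r^2}$ and $t:=(\log 2)/J$. All norms are taken at $x$. A sum of some of the spaces $V_i$ of Lemma \ref{lem commute} will be called a coordinate subspace.

Let $s,s'\in S$ and $H:=\langle s,s'\rangle$. We claim that there is an $H$-invariant coordinate subspace $U$ such that
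\begin{equation}\label{eq U}
\dim U\le2r,\qquad U=(s-1)U+(s'-1)U,
\end{equation}
and such that $H$ acts on $U^\perp$ through a group of order at most $J$.

Let $P$ be the sum of the supports of $s$ and $s'$. For $h\in H$ the map $h-1$ vanishes on $P^\perp$ and has image in $P$. So these maps lie in a linear space of dimension at most $4r^2$. Let $H_0$ be the subgroup generated by the elements $a\in H$ with $\|a-1\|\le\frac1{40}$. By (\ref{eq norms}), a word $h$ of length at most $J$ in $s^{\pm1},s'^{\pm1}$ satisfies $\|h^{\pm1}\|\le2$ and $\|h-1\|\le3$. By packing, among any $J+1$ such words there are two, $h$ and $h'$, with $\|h-h'\|\le\frac1{80}$, and then $h^{-1}h'\in H_0$. Since the Schreier graph of $H/H_0$ is connected, it follows that $[H:H_0]\le J$ and that every left coset contains a word of length at most $J$.

The normal closure $H_1$ of $H_0$ in $H$ is therefore generated by elements $hah^{-1}$ with $\|h^{\pm1}\|\le2$ and $\|a-1\|\le\frac1{40}$. These elements are small at $x$. Let $U\subseteq P$ be the sum of their supports. It is a coordinate subspace, and $U^\perp$ is the fixed space of $H_1$. Hence $U$ is $H$-invariant and $H$ acts on $U^\perp$ through $H/H_1$. As $V=U\oplus U^\perp$, we have
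$$U=\sum_{h\in H_1}(h-1)U\subseteq(s-1)U+(s'-1)U\subseteq U.$$
The claim is proved.

For $s\in S$, the $s$-invariant coordinate subspaces are closed under intersections and orthogonal complements. So $V$ is the orthogonal sum of the minimal non-zero ones, and $s$ acts non-trivially on at most $r$ of these. Let $W_s$ be the sum of those minimal ones which have dimension at most $2r$ and on which $s$ acts non-trivially. Then $W_s$ is $s$-invariant, $\dim W_s\le2r^2$, and $(s-1)U\subseteq W_s$ for every $s$-invariant coordinate subspace $U$ of dimension at most $2r$. There are at most $(n+2)^{2r^2}$ possibilities for $W_s$. We may therefore assume that $W_s=W$ is the same for all $s\in S$.

For any $s,s'\in S$, Equation (\ref{eq U}) now gives $U\subseteq W$. Thus the restriction of $s^{-1}s'$ to $W^\perp$ has order at most $J$ and rank at most $2r$. Let $T$ be the finite set of non-zero real numbers of the form $\sum_{i=1}^{2r}(\zeta_i-1)$, where the $\zeta_i$ are roots of unity of order at most $J$. It depends only on $r$. Let $Z_1,\ldots,Z_N$ be the distinct restrictions to $W^\perp$ of the elements of $S$. For $i\ne j$ we have $\tr(Z_i^{-1}Z_j-1)\in T$. Consequently, the polynomials
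$$f_i(Z):=\prod_{\lambda\in T}\left(\tr(Z_i^{-1}Z-1)-\lambda\right)$$
on $\End(W^\perp)$ satisfy $f_i(Z_i)\ne0$ and $f_i(Z_j)=0$ for $i\ne j$. They are linearly independent, so $N\le((n+1)^2+1)^{|T|}$.

Finally, the elements of $S$ with a given restriction to $W^\perp$ have norm at most $2$ and lie in an affine space of dimension $(\dim W)^2\le4r^4$. By packing there are at most $(1+8/\delta)^{4r^4}$ of them.
\end{proof}

From now on $\tau:=t/2$, and all balls are closed.

\medskip
\noindent{\bf Step B:} We turn a bound on the number of subspaces near a point into a bound on their total volume.

\begin{lemma}\label{lem tube}
Let $k\ge2$ and let $\Lambda$ be a cocompact lattice in $\Isom(\Hy^k)$. Let $\mathcal E$ be a countable $\Lambda$-invariant family of proper subspaces of codimension at most $r+1$, and let $E^*\subseteq E$, $E\in\mathcal E$, be an equivariant family of Borel sets. If every ball of radius $\tau$ meets $E^*$ for at most $N$ members $E$ of $\mathcal E$, then
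$$\sum_{E\bmod\Lambda}\vol(E^*/\Lambda_E)\le CNe^{-ck}\vol(\Hy^k/\Lambda),$$
where $\Lambda_E$ is the setwise stabilizer of $E$ and $\vol(E^*/\Lambda_E)$ is the volume in dimension $\dim E$.
\end{lemma}

\begin{proof}
We begin with an estimate for an elliptic isometry $g$. Let $\theta$ be the spectral radius of $g-1$ and let $R=\dist(x,\Fix(g))$. Then
\begin{equation}\label{eq rotation}
\theta e^R\le\tfrac1{100}\quad\Longrightarrow\quad g\text{ is small at }x.
\end{equation}
Indeed, we may assume that $R>0$. Let $y$ be the projection of $x$ to $\Fix(g)$, let $w$ be the unit tangent vector at $y$ pointing to $x$, and put $u_\pm=(y\pm w)/\sqrt2$. The transvection $b$ from $y$ to $x$ acts as $e^R$, $e^{-R}$ and $1$ on the spaces $\R u_+$, $\R u_-$ and $\{y,w\}^\perp$, which are mutually orthogonal for $|\cdot|_y$. We have $\|g-1\|_x=\|b^{-1}(g-1)b\|_y$. Each of the nine blocks of $g-1$ has norm at most $\theta$, and conjugation multiplies eight of them by at most $e^R$. The remaining one, from $\R u_+$ to $\R u_-$, is multiplied by $e^{2R}$, but its norm is only $\frac14|gw-w|_y^2\le\frac14\theta^2$. So $\|g-1\|_x\le8\theta e^R+\frac14\theta^2e^{2R}$, which gives (\ref{eq rotation}).

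Fix $E\in\mathcal E$ of codimension $d$, and let $K\subseteq\mathrm O(d)$ be its pointwise stabilizer in $\Lambda$. Let $T_E$ be the set of points within distance $\tau$ of $E$ whose projection to $E$ lies in $E^*$. Then
\begin{equation}\label{eq tube}
\begin{split}
\vol(T_E/\Lambda_E)&=\frac{\vol(E^*/\Lambda_E)}{|K|}\,\sigma_{d-1}\int_0^\tau\sinh^{d-1}u\,\cosh^{k-d}u\,du\\
&\ge\frac{c\cosh^k(\tau/2)}{|K|}\vol(E^*/\Lambda_E).
\end{split}
\end{equation}
We will replace $T_E$ by a set $\Omega_E$ for which the factor $|K|$ disappears.

If $K\ne1$, let $\theta$ be the minimum of the spectral radius of $g-1$ over $g\in K\setminus\{1\}$. By Jordan's theorem, $K$ has an abelian subgroup of index at most $C$. Hence it has a subgroup of index at most $C$ in a torus $\mathrm{SO}(2)^j$ with $j\le d/2$. This subgroup is $\theta$-separated, so
\begin{equation}\label{eq jordan}
|K|\le C\theta^{-d/2}.
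\end{equation}
Put $\theta_0:=e^{-\tau}/100$. If $K=1$ or $\theta\ge\theta_0$ then $|K|\le C$, and we set $\Omega_E:=T_E$. Otherwise let $D:=\log(\theta_0/\theta)$ and set
$$\Omega_E:=\bigcup_g\Phi_{\Fix(g),D}\left(T_E\setminus\Fix(g)\right),$$
where $g$ runs over the elements of $K$ which attain the minimum $\theta$. The family $(\Omega_E)$ is equivariant. In the second case, each map $\Phi_{\Fix(g),D}$ commutes with the centralizer of $K$ in $\Lambda_E$, which has finite index in $\Lambda_E$. By expansion,
$$\vol(\Omega_E/\Lambda_E)\ge(\cosh D)^{k-1}\vol(T_E/\Lambda_E).$$
Since $k-1\ge k/2\ge d/2$, Equation (\ref{eq jordan}) gives
$$(\cosh D)^{k-1}\ge(\cosh D)^{d/2}\ge\left(\frac{\theta_0}{2\theta}\right)^{d/2}\ge c|K|.$$
Thus, by (\ref{eq tube}), in both cases
\begin{equation}\label{eq omega}
\vol(\Omega_E/\Lambda_E)\ge c\cosh^k(\tau/2)\vol(E^*/\Lambda_E).
\end{equation}

It remains to bound the multiplicity. Let $x\in\Omega_E$. In the first case $E^*$ meets the $\tau$-ball around $x$. In the second case $x=\Phi_{\Fix(g),D}(x')$ with $x'\in T_E$. The element $g$ has rank at most $r+1$, and it is small at $x$ by (\ref{eq rotation}), since $\dist(x,\Fix(g))\le\tau+D$. The points $x$ and $x'$ have the same projection $z$ to $\Fix(g)$. This projection is $1$-Lipschitz and fixes $E$, so $E^*$ meets the $\tau$-ball around $z$. By Lemma \ref{lem commute}(c), applied to $\Lambda$, there are at most $(k+3)^{r+1}$ possibilities for $z$ once $x$ is given. So $x$ lies in $\Omega_E$ for at most $N(1+(k+3)^{r+1})$ members $E$. The lemma follows from (\ref{eq unfold}) and (\ref{eq omega}).
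\end{proof}

\medskip
\noindent{\bf Step C:} From now on $\Gamma$ is as in Proposition \ref{prop mass}. Let $E\subsetneq F$ be flats. The group $G_E$ is a point stabilizer, so it is generated by elements of rank at most $r$. Intersecting $F$ with their fixed sets one at a time, we get a chain of flats
\begin{equation}\label{eq chain}
F=F_0\supsetneq F_1\supsetneq\cdots\supsetneq F_l=E,\qquad F_i=F_{i-1}\cap\Fix(s_i),
\end{equation}
where each $s_i\in G_E$ has rank at most $r$. The dimension drops by at most $r$ at each step.

Put
$$\eps:=\frac1{160(n+3)^{4r}}.$$
The \emph{thick part} $F^+$ of a flat $F$ is the set of $y\in F$ such that every $g\in\Gamma$ of rank at most $2r$ with $\|g-1\|_y\le\eps$ belongs to $G_F$.

\begin{lemma}\label{lem local}
Let $F$ be a flat and let $x\in F$. There are at most $n^C$ flats $E\subsetneq F$ of codimension at most $r+1$ in $F$ such that $E^+$ meets the $\tau$-ball around $x$.
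\end{lemma}

\begin{proof}
Let $A$ be the set of $g\in\Gamma$ of rank at most $2r$ with $\|g-1\|_x\le\eps/2$, and let $F'$ be the set of points of $F$ fixed by all of $A$. Since $e^{2\tau}\le2$, Equation (\ref{eq norms}) shows that every flat $E$ as in the statement lies in $F'$.

Let $S$ be the set of elliptic elements of $\Gamma$ of rank at most $r$ which move $x$ by at most $t$. If $s,s'\in S$ and $\|s-s'\|_x\le\eps/4$ then $s's^{-1}\in A$, and hence $F'\cap\Fix(s)=F'\cap\Fix(s')$. Applying Lemma \ref{lem count} to a maximal $\eps/4$-separated subset of $S$, we see that there are at most $n^C$ different sets $F'\cap\Fix(s)$ with $s\in S$. The elements $s_i$ in (\ref{eq chain}) fix a point within $\tau$ of $x$, so they belong to $S$. Thus $E$ is the intersection of at most $r+1$ of these sets.
\end{proof}

\begin{lemma}\label{lem thick}
If $F$ is a flat of dimension at least $2$ then $$\vol(F^+/\Gamma_F)\ge\tfrac12\vol(F/\Gamma_F).$$
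\end{lemma}

\begin{proof}
Let $I$ be the set of subspaces $\Min(g)$, where $g\in\Gamma\setminus G_F$ has rank at most $2r$. No member of $I$ contains $F$, because $\dim F\ge2$. For $Y\in I$ and $\eta>0$ let $\Omega_Y(\eta)$ be the set of $y\in F$ for which there is $g\in\Gamma$ of rank at most $2r$ with $\Min(g)=Y$ and $\|g-1\|_y\le\eta$. The sets $\Omega_Y(\eps)$ cover $F\setminus F^+$.

Let $\Delta_Y$ be the stabilizer of $Y$ in $\Gamma_F$. We claim that it preserves a proper subspace $E_Y$ of $F$. If $Y$ meets $F$, take $Y\cap F$. If $Y$ is at positive distance from $F$, take the foot of the common perpendicular. In the remaining case $Y$ and $F$ have a unique common ideal point. Then the image of $\Delta_Y$ in $\bG_F$ is elementary, so it preserves a point or a geodesic of $F$.

Define $D$ by $e^D=4(n+3)^{2r}$, so that $e^{2D}\eps=\frac1{10}$. By (\ref{eq norms}), the map $\Phi_{E_Y,D}$ of $F$ sends $\Omega_Y(\eps)\setminus E_Y$ into $\Omega_Y(\frac1{10})$. By expansion,
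$$\vol\left(\Omega_Y(\tfrac1{10})/\Delta_Y\right)\ge\cosh D\cdot\vol\left(\Omega_Y(\eps)/\Delta_Y\right).$$
By Lemma \ref{lem commute}(c), each point lies in $\Omega_Y(\frac1{10})$ for at most $(n+3)^{2r}$ members $Y$. Applying (\ref{eq unfold}) to both families, with $\Delta=\Gamma_F$, we obtain
$$\vol\left((F\setminus F^+)/\Gamma_F\right)\le\frac{(n+3)^{2r}}{\cosh D}\vol(F/\Gamma_F)\le\tfrac12\vol(F/\Gamma_F),$$
as required.
\end{proof}

\medskip
\noindent{\bf Step D:} Lemma \ref{lem thick} does not cover the flats of dimension $0$, which we call \emph{vertices}. A vertex is \emph{thick} if it equals its thick part. A \emph{short axis} is the axis of a loxodromic $g\in\Gamma$ such that $g-1$ has spectral radius at most $\eps$. Such an element is small at every point within distance $1$ of its axis. By Lemma \ref{lem commute}(a), a ball of radius $1$ meets at most one short axis.

The second part of the next lemma uses the same observation as Lemma 4 of \cite{Me}.

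\begin{lemma}\label{lem vertex}
A vertex which is not thick lies on a short axis. The vertices on a given short axis belong to at most two $\Gamma$-orbits.
\end{lemma}

\begin{proof}
Let $p$ be a vertex, and let $A$ be the group generated by the elements $g\in\Gamma$ with $\|g-1\|_p\le\eps$. It is abelian, and $G_p$ permutes its generators by conjugation. If all the generators are elliptic then $AG_p$ is a finite group. It has a fixed point, which can only be $p$, and so $p$ is thick. Otherwise the loxodromic generators have a common axis $\ell$, which is short and $G_p$-invariant. The point of $\ell$ nearest to $p$ is fixed by $G_p$, so $p\in\ell$.

Now let $p$ be any vertex on a short axis $\ell$. No other short axis passes through $p$, so $G_p$ preserves $\ell$. Since $G_p$ fixes only $p$, it contains an element which reverses $\ell$. Thus the stabilizer of $\ell$ acts on $\ell$ as a discrete infinite dihedral group, and $p$ is the center of one of its reflections. These centers form two orbits.
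\end{proof}

\begin{lemma}\label{lem axes}
Let $F$ be a flat with $2\le\dim F\le r+1$. Let $\mathcal L_F$ be the set of short axes which lie in $F$ but in no smaller flat $F'\subsetneq F$ of dimension at least $2$. The number of $\Gamma_F$-orbits in $\mathcal L_F$ is at most $C\vol(F/\Gamma_F)$.
\end{lemma}

\begin{proof}
Put $\Lambda=\bG_F$ and $k=\dim F$. In this proof norms and the sets $\Min(g)$ refer to the action of $\Lambda$ on $F$. For $\ell\in\mathcal L_F$ let $\Delta_\ell$ be the subgroup of $\Lambda$ which preserves $\ell$ and its orientation. It has index at most $2$ in the stabilizer $\Lambda_\ell$. Every non-trivial $g\in\Delta_\ell$ satisfies $\Min(g)=\ell$. Indeed, either $g$ translates along $\ell$, or its fixed set is a flat which contains $\ell$ and is properly contained in $F$.

For $z\in F$ put $\theta_\ell(z):=\min\{\|g-1\|_z\mid g\in\Delta_\ell\setminus\{1\}\}$, with $\min\emptyset=\infty$, and let
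$$\Omega_\ell:=\{z\in F\mid\dist(z,\ell)\le1\ \text{ or }\ \theta_\ell(z)\le\tfrac1{10}\}.$$
By Lemma \ref{lem commute}(c), applied to $\Lambda$, a point lies in $\Omega_\ell$ for at most $1+(k+3)^{k+1}\le C$ axes $\ell$. By (\ref{eq unfold}) it is enough to show that $\vol(\Omega_\ell/\Lambda_\ell)\ge c$.

Consider a ray in $F$ which starts on $\ell$ and is perpendicular to it. Along this ray the displacement of each $g\in\Delta_\ell\setminus\{1\}$ increases to infinity, and at its starting point only finitely many elements have displacement below any given bound. Since $\|g-1\|_z\ge e^{\dist(z,gz)}-1$, the continuous function $\theta_\ell$ tends to infinity along the ray. Put $\eta=e^{-2}/10$. There is therefore a point $x\in F$ such that either $x\in\ell$ and $\theta_\ell(x)\ge\eta$, or $\theta_\ell(x)=\eta$. In both cases the unit ball around $x$ in $F$ lies in $\Omega_\ell$.

The elements of $\Delta_\ell$ which move $x$ by at most $2$ have norm at most $e^2$ at $x$ and are $e^{-2}\eta$-separated. They lie in a space of dimension $(k+1)^2$, so by packing there are at most $C$ of them. Hence the unit ball maps to $F/\Delta_\ell$ with multiplicity at most $C$, and $\vol(\Omega_\ell/\Lambda_\ell)\ge c$.
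\end{proof}

\medskip
\noindent\emph{Proof of Proposition \ref{prop mass}.} Let $F$ be a flat of dimension $k\ge2$, and let $\mathcal E_F$ be the family of flats $E\subsetneq F$ of codimension at most $r+1$ in $F$. If $E$ is a vertex lying on a short axis which is not contained in $F$, put $E^*:=E$. In all other cases put $E^*:=E^+$. A ball of radius $\tau$ contains at most one vertex of the first kind, since it meets at most one short axis and an axis not contained in $F$ meets $F$ at most once. By Lemma \ref{lem local} we can apply Lemma \ref{lem tube} to $\bG_F$ with $N=n^C$. This gives
\begin{equation}\label{eq step}
\sum_{E\in\mathcal E_F\bmod\Gamma_F}\vol\left(E^*/(\Gamma_E\cap\Gamma_F)\right)\le n^Ce^{-ck}\vol(F/\Gamma_F).
\end{equation}

Call a flat \emph{admissible} if it lies in an $m$-dimensional flat. Let $E$ be an admissible flat of dimension $j$, where $2\le j<m$. By (\ref{eq chain}) it lies in an admissible flat $F$ with $j<\dim F\le j+r$. By Lemma \ref{lem thick}, the term of $E$ in (\ref{eq step}) is at least $\frac12\vol(E/\Gamma_E)$.

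Next, let $p$ be an admissible vertex. Choose $F$ minimal among the admissible flats of dimension at least $2$ which contain $p$. In a chain (\ref{eq chain}) from $F$ to $p$ we have $\dim F_1\le1$, so $\dim F\le r+1$. By Lemma \ref{lem vertex}, either $p$ contributes $1$ to the left hand side of (\ref{eq step}), or $p$ lies on a short axis contained in $F$. In the second case the axis belongs to $\mathcal L_F$, by the minimality of $F$. By Lemmas \ref{lem vertex} and \ref{lem axes}, at most $C\vol(F/\Gamma_F)$ orbits of vertices arise in this way from the orbit of $F$.

We sum these estimates over the orbits of admissible flats $F$. Since $\sigma_k/\sigma_j\le\pi^{k-j}$ for $k\ge j$, we get, for $0\le j<m$ with $j\ne1$,
\begin{equation}\label{eq rec}
M_j\le n^C\sum_ke^{-ck}M_k,
\end{equation}
where the sum is over $\max(j+1,2)\le k\le\min(j+r+1,m)$.

Fix the constants $C$ and $c$ of (\ref{eq rec}) and put $Q:=(r+1)n^C$. For every $j$ as above there is $k$ with $j<k\le m$, $k\ge2$ and $M_j\le Qe^{-ck}M_k$. Iterating, we find $j<k_1<\cdots<k_l=m$ such that
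$$M_j\le M_m\prod_{i=1}^lQe^{-ck_i}.$$
The last factor is $Qe^{-cm}$. Every factor is at most $Q$, and a factor exceeds $1$ only if $k_i<(\log Q)/c$. Therefore
$$\sum_{0\le j<m,\ j\ne1}M_j\le n\,Q^{1+(\log Q)/c}\,e^{-c(n-1)}M_m.$$
Since $\log Q=O(\log n)$, the right hand side is at most $e^{-cn/2}M_m$ when $n$ is large enough in terms of $r$. This proves Proposition \ref{prop mass}. \qed

\begin{thebibliography}{HLMW}
\bibitem[Br]{Br} K.S.~Brown, {\it Complete Euler characteristics and fixed-point theory.} J. Pure Appl. Algebra {\bf 24} (1982), 103--121.
\bibitem[Bu]{Bu} V.O.~Bugaenko, {\it Arithmetic crystallographic groups generated by reflections, and reflective hyperbolic lattices.} Adv. Soviet Math. {\bf 8} (1992), 33--55.
\bibitem[DGS]{DGS} P.~Delsarte, J.M.~Goethals and J.J.~Seidel, {\it Spherical codes and designs.} Geom. Dedicata {\bf 6} (1977), 363--388.
\bibitem[Gr]{Gr} M.~Gromov, {\it Manifolds: Where do we come from? What are we? Where are we going?} In: The Poincar\'e conjecture, Clay Math. Proc. {\bf 19} (2014), 81--144.
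\bibitem[HLMW]{HLMW} H.M.~Hilden, M.T.~Lozano, J.M.~Montesinos and W.C.~Whitten, {\it On universal groups and three-manifolds.} Invent. Math. {\bf 87} (1987), 441--456.
\bibitem[Ko]{Ko} A.~Kolpakov, {\it Linear programming certificates for dimension bounds of hyperbolic Coxeter polytopes.} Preprint, arXiv:2611.31913 (2026).
\bibitem[La]{La} C.~Lange, {\it When is the underlying space of an orbifold a manifold?} Trans. Amer. Math. Soc. {\bf 372} (2019), 2799--2828; arXiv:1307.4875.
\bibitem[Me]{Me} C.~Meiri, {\it On the non-amenability of the reflective quotient I: The rational case.} arXiv preprint (January 2014).
\bibitem[MH]{MH} J.~Milnor and D.~Husemoller, {\it Symmetric bilinear forms.} Springer-Verlag (1973).
\bibitem[Mi]{Mi} Y.~Miyamoto, {\it Volumes of hyperbolic manifolds with geodesic boundary.} Topology {\bf 33} (1994), 613--629.
\bibitem[PP]{PP} D.~Panov and A.~Petrunin, {\it Telescopic actions.} Geom. Funct. Anal. {\bf 22} (2012), 1814--1831; arXiv:1104.4814.
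\bibitem[Ra]{Ra} M.S.~Raghunathan, {\it Discrete subgroups of Lie groups.} Springer-Verlag (1972).
\bibitem[Sa]{Sa} I.~Samet, {\it Betti numbers of finite volume orbifolds.} Geom. Topol. {\bf 17} (2013), 1113--1147.
\bibitem[Vi]{Vi} E.B.~Vinberg, {\it The absence of crystallographic groups of reflections in Lobachevsky spaces of large dimension.} Trudy Moskov. Mat. Obshch. {\bf 47} (1984), 68--102.
\end{thebibliography}

\end{document}
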